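\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Dimension-free frequency gaps in the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the frequency gaps around the integers in the thin obstacle problem do not close as the dimension grows. In every dimension, a non-integer frequency $\lambda>2$ satisfies $\dist(\lambda,\Z)>\frac13\sqrt{\log\lambda/\lambda}$, and there are no frequencies in $(3,\frac{17}5]\cup[\frac{11}3,4)$. The same holds for the parabolic problem. Conversely, we construct homogeneous solutions in high dimensions with $0<\dist(\lambda,\Z)=o(\lambda^{-1/4})$, so a power of $\lambda$ must be lost. The lower bounds come from the positivity of the Mehler kernel. The examples come from a variational argument, with test functions built from BCH codes.
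\end{abstract}

\section{Introduction and main results}

A basic open problem on the thin obstacle (or Signorini) problem is to find the degrees of its homogeneous solutions; see \cite{CSV,FR,FS2}. Write $X=(x,y)\in\R^n\times\R$. A \emph{solution} is a function $u\in H^1_{\rm loc}(\R^{n+1})$, even in $y$, which locally minimizes the Dirichlet energy among functions that are nonnegative on $\{y=0\}$. Solutions are $C^1$ in $\{y\ge0\}$ by \cite{C}, and they satisfy
\begin{equation}\label{E.thin}
\left\{\begin{aligned}
&\Delta u=0&&\text{in }\{y>0\},\\
&u\ge0,\quad -\partial_yu\ge0,\quad u\,\partial_yu=0\quad&&\text{on }\{y=0\}.
\end{aligned}\right.
\end{equation}
We call $\lambda>0$ a \emph{frequency}, and write $\lambda\in\F_n$, if there is a nonzero solution in $\R^{n+1}$ which is homogeneous of degree $\lambda$. These numbers are the possible vanishing orders of a solution at a contact point. They also govern the expansions at singular points of the classical obstacle problem \cite{FiS}. Adding a dummy variable shows that $\F_n\subset\F_{n+1}$, and we set $\F:=\bigcup_n\F_n$.

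In the plane, $\F_1=\{1,2,3,\dots\}\cup\{\frac32,\frac72,\frac{11}2,\dots\}$. Two restrictions are known to hold uniformly in the dimension. Athanasopoulos, Caffarelli and Salsa \cite{ACS} proved that $\F\cap(1,2)=\{\frac32\}$. Franceschini and Savin \cite{FS1,FS2} proved that $\F$ misses all the intervals $(2k,2k+1)$. The remaining intervals $(m,m+1)$, with $m\ge3$ odd, behave differently: in \cite{FS2} solutions in $\R^3$ are constructed with frequencies $\lambda_m\in(m,m+1)$ such that $m+1-\lambda_m\to0$.

In each fixed dimension, the endpoints of these intervals are isolated frequencies. Colombo, Spolaor and Velichkov \cite{CSV} proved this for even integers by means of epiperimetric inequalities. Savin and Yu \cite{SY} proved it for all integers by compactness. Carducci and Velichkov \cite{CV} gave an epiperimetric proof at odd integers, and Carducci, Colombo and Torres-Latorre \cite{CCT} obtained a parabolic version. All of these gaps depend on $n$. To our knowledge, no explicit gap to the right of $3$ has been given even in $\R^3$, and the following question has remained open:

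\begin{quote}
\emph{Can non-integer frequencies approach a fixed integer as the dimension tends to infinity? If not, how wide is the gap?}
\end{quote}

Our main result answers the first part in the negative, with explicit constants.

\begin{theorem}\label{T.gap}
Let $\lambda>2$ be a non-integer frequency, in any dimension. Then
\begin{equation}\label{E.gap}
\dist(\lambda,\Z)>\frac13\sqrt{\frac{\log\lambda}{\lambda}}\,.
\end{equation}
Moreover, if $3<\lambda<4$, then
\begin{equation}\label{E.first}
\frac{17}5<\lambda<\frac{11}3\,.
\end{equation}
\end{theorem}

\begin{remark}
Since $\frac72\in\F_1$, the gap to the right of $3$ has length between $\frac25$ and $\frac12$ in every dimension. We prove Theorem \ref{T.gap} for the larger class of self-similar solutions of the parabolic Signorini problem in Definition \ref{D.profile}.
\end{remark}

One consequence is a Liouville theorem with an exponent that does not depend on the dimension.

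\begin{corollary}\label{C.Liouville}
If a solution in $\R^{n+1}$ satisfies $|u(X)|\le C(1+|X|)^{17/5}$, then $|u(X)|\le C'(1+|X|)^3$ for some $C'$.
\end{corollary}

The examples of \cite{FS2} show that the right-hand side of \eqref{E.gap} cannot be replaced by a constant. Our second result shows that it cannot be replaced by $c\lambda^{-1/4}(\log\lambda)^{-A}$ either, for any $c,A>0$.

\begin{theorem}\label{T.examples}
For infinitely many odd integers $m$ there is $\lambda\in\F$ with
\[
0<m+1-\lambda<m^{-1/4}\exp\Big(-\frac1{20}\sqrt{\log m}\Big).
\]
\end{theorem}

These results answer the second part of the question only up to the value of an exponent. The infimum of those $\theta$ for which $\dist(\lambda,\Z)\ge c_\theta\lambda^{-\theta}$ on $\F\setminus\Z$ lies in $[\frac14,\frac12]$, and we do not determine it. We also do not know whether the gap to the right of an odd integer $m$ tends to zero with $m$. The full description of $\F_n$ for $n\ge2$ remains open.

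\subsection{Strategy of the proofs}

A homogeneous harmonic function is an eigenfunction of the Ornstein--Uhlenbeck operator $\Delta-X\cdot\nabla$. This operator is a standard tool in the parabolic problem \cite{DGPT}. Its advantage here is that, in the Hermite basis, the map from $v=u(\cdot,0)$ to $w=-\partial_yu(\cdot,0)$ is diagonal, with eigenvalues $\sqrt2\,a_\ell$ that do not involve $n$.

The condition $vw=0$ says that the quadratic form with coefficients $a_\ell$ vanishes at $v$, and that the form with coefficients $1/a_\ell$ vanishes at $w$. Both forms are indefinite. However, when $\lambda$ is near an integer, we can bound one of them below by the form of a pointwise positive kernel, namely a Mehler kernel with negative correlation. This contradicts $v,w\ge0$. Using only the mode $\ell=0$ amounts to the argument of \cite{FS1}. The idea of playing the sign of a kernel against the signs of its eigenvalues is that of Delsarte's linear programming bound \cite{D}. This part is done in Section \ref{S.spectrum}.

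Section \ref{S.crossing} contains the converse. We minimize the spherical version of the second form over probability measures, and show that a solution appears when the minimum crosses zero as $\lambda$ varies. The finite-dimensional model is the familiar fact that nonnegative zeros of a copositive form solve a linear complementarity problem \cite{CPS}. It then suffices to find one nonnegative test function with very little mass in low even degrees and much mass in degree $m$. We obtain it from the small $k$-wise independent sample spaces of Alon, Babai and Itai \cite{ABI}.

\section{The Dirichlet-to-Neumann spectrum in Gauss space}\label{S.spectrum}

Let $\gamma_n$ be the standard Gaussian measure on $\R^n$, and let $d\gamma=e^{-y^2/2}\,d\gamma_n\,dy$ on $\{y>0\}$. We denote by $H_\alpha$ the orthonormal Hermite polynomials, so that $(\Delta-x\cdot\nabla)H_\alpha=-|\alpha|H_\alpha$. For $f\in L^2(\gamma_n)$, we write $f_\ell$ for its projection onto the span of $\{H_\alpha:|\alpha|=\ell\}$.

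\begin{definition}\label{D.profile}
A \emph{profile of order} $\lambda>0$ is a nonzero $U\in C^2(\{y>0\})\cap C^1(\{y\ge0\})$ with $U,\nabla U\in L^2(\gamma)$ and
\begin{equation}\label{E.OU}
\Delta U-X\cdot\nabla U+\lambda U=0\quad\text{in }\{y>0\},
\end{equation}
such that $v:=U(\cdot,0)$ and $w:=-\partial_yU(\cdot,0)$ belong to $L^2(\gamma_n)$ and satisfy $v\ge0$, $w\ge0$, $vw=0$.
\end{definition}

Equation \eqref{E.OU} says that $(-2t)^{\lambda/2}U(X/\sqrt{-2t})$ solves the heat equation for $t<0$. Thus profiles describe backward self-similar solutions of the parabolic Signorini problem. A nonzero $\lambda$-homogeneous solution of \eqref{E.thin} is a profile of order $\lambda$, because $X\cdot\nabla u=\lambda u$ and both $u$ and $\nabla u$ grow polynomially.

For $\lambda\notin\Z$ we set
\[
a(t):=\frac{\Gamma(\frac{t+1}2)}{\Gamma(\frac t2)},\qquad a_\ell:=a(\ell-\lambda)\quad(\ell=0,1,2,\dots).
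\]
Each $a_\ell$ is finite and nonzero. The properties of $a$ that we use are listed in Appendix \ref{A.gamma}. Consider the following two conditions on a pair $(C,\rho)\in(0,\infty)\times(0,1)$:
\begin{align}
a_\ell&\ge C(-\rho)^\ell\quad\text{for all }\ell\ge0,\tag{D}\label{E.D}\\
1/a_\ell&\ge C(-\rho)^\ell\quad\text{for all }\ell\ge0.\tag{N}\label{E.N}
\end{align}
This section proves the next two propositions.

\begin{proposition}\label{P.obstruction}
Suppose that there is a profile of order $\lambda\notin\Z$, in some dimension. Then $\lfloor\lambda\rfloor$ is odd, and no pair $(C,\rho)$ satisfies \eqref{E.D} or \eqref{E.N}.
\end{proposition}

\begin{proposition}\label{P.pairs}
Let $m\ge3$ be odd, $\delta:=\sqrt{\log m/m}$, and $\lambda=m+\mu$ with $0<\mu<1$.
\begin{itemize}
\item[(i)] If $\mu\le\delta/3$, then some pair satisfies \eqref{E.D}.
\item[(ii)] If $1-\mu\le\delta/3$, then some pair satisfies \eqref{E.N}.
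\item[(iii)] If $m=3$ and $\mu\le\frac25$, then $(\frac95,\frac23)$ satisfies \eqref{E.D}.
\item[(iv)] If $m=3$ and $\mu\ge\frac23$, then $(\frac98,\frac78)$ satisfies \eqref{E.N}.
\end{itemize}
\end{proposition}

\subsection{Proof of Proposition \ref{P.obstruction}}

\begin{lemma}\label{L.multiplier}
For a profile of order $\lambda\notin\Z$ we have $w_\ell=\sqrt2\,a_\ell v_\ell$ for all $\ell$. Neither $v$ nor $w$ vanishes identically.
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth on $\{y\ge0\}$, with $\varphi$ and $\nabla\varphi$ of polynomial growth. Multiply \eqref{E.OU} by $\varphi$ and a cutoff, and integrate by parts. The cutoff can be removed because $U,\nabla U\in L^2(\gamma)$ and $w\in L^2(\gamma_n)$. This gives
\begin{equation}\label{E.weak}
\int(\nabla U\cdot\nabla\varphi-\lambda U\varphi)\,d\gamma=\int w\,\varphi(\cdot,0)\,d\gamma_n .
\end{equation}

Fix $\alpha$ with $|\alpha|=\ell$, put $\nu=\lambda-\ell$, and let $h(y)=e^{y^2/4}D_\nu(y)$, where $D_\nu$ is the parabolic cylinder function. By \cite[Chapter 12]{NIST}, $h''-yh'+\nu h=0$, the functions $h$ and $h'$ grow at most polynomially as $y\to+\infty$, and
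\[
h(0)=\frac{2^{\nu/2}\sqrt\pi}{\Gamma(\frac{1-\nu}2)},\qquad
-h'(0)=\frac{2^{(\nu+1)/2}\sqrt\pi}{\Gamma(-\frac\nu2)} .
\]
In particular $-h'(0)/h(0)=\sqrt2\,a_\ell$. The function $\varphi=H_\alpha(x)h(y)$ solves \eqref{E.OU}. Integrating by parts in the other direction, the left-hand side of \eqref{E.weak} equals $-h'(0)\int vH_\alpha\,d\gamma_n$. The right-hand side is $h(0)\int wH_\alpha\,d\gamma_n$. This proves the identity.

If one of $v,w$ vanishes, then both do. In that case take for $\varphi$ a Hermite polynomial in $\R^{n+1}$, of degree $j$ and even in $y$. Then \eqref{E.weak} gives $(j-\lambda)\int U\varphi\,d\gamma=0$. These polynomials are complete in $L^2(\gamma)$, so $U=0$, a contradiction.
\end{proof}

The means $v_0$ and $w_0$ are positive, so $a_0>0$. By \eqref{E.reflection}, $a_0=-\tan(\pi\lambda/2)\,a(\lambda+1)$. Hence $\lfloor\lambda\rfloor$ is odd.

Next, Lemma \ref{L.multiplier} and $vw=0$ give
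\begin{equation}\label{E.zero}
\sum_{\ell}a_\ell\|v_\ell\|^2=0,\qquad\sum_{\ell}a_\ell^{-1}\|w_\ell\|^2=0 .
\end{equation}
Both series converge absolutely, since $v,w\in L^2(\gamma_n)$.

Let $0<\rho<1$, and let $\xi,\xi'$ be jointly Gaussian standard vectors in $\R^n$ with cross-covariance $-\rho I$. Their joint density is positive everywhere. By Mehler's formula, every nonnegative $f\in L^2(\gamma_n)\setminus\{0\}$ satisfies
\begin{equation}\label{E.Mehler}
\sum_\ell(-\rho)^\ell\|f_\ell\|^2=\mathbb E\,[f(\xi)f(\xi')]>0 .
\end{equation}
If \eqref{E.D} held, then \eqref{E.Mehler} with $f=v$ would make the first sum in \eqref{E.zero} positive. If \eqref{E.N} held, then \eqref{E.Mehler} with $f=w$ would make the second sum positive. \qed

\subsection{Proof of Proposition \ref{P.pairs}}

Set $\tau:=\tan(\pi\mu/2)$ and $b_j:=a(j+1+\mu)$. By \eqref{E.reflection}, for $0\le j\le m$,
\begin{equation}\label{E.signs}
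a_{m-j}=\begin{cases}-\tau\,b_j&\text{if $j$ is even},\\ \tau^{-1}b_j&\text{if $j$ is odd},\end{cases}
\end{equation}
while $a_{m+j}=a(j-\mu)>0$ for $j\ge1$. So the negative eigenvalues are exactly those with $\ell\le m$ odd. By \eqref{E.bounds},
\begin{equation}\label{E.b}
\frac{j+\mu}2\le b_j^2\le\frac{j+2}2 .
\end{equation}

In (i) and (ii) we choose $\kappa,\sigma>0$ and take $\rho=e^{-\sigma}$ and $C=\kappa e^{\sigma m}$. Then $C(-\rho)^\ell=(-1)^\ell\kappa e^{\sigma(m-\ell)}$. Since $\delta^2\le1/e$ and $\tan s\le s/(1-s^2/2)$ for $0<s<1$, we also have
\begin{equation}\label{E.tan}
\frac\delta3<\frac14,\qquad\tan^2\frac{\pi\delta}6\le\frac8{25}\,\delta^2<\frac4{25}.
\end{equation}

\subsubsection{Proof of (i)}

Take $\kappa=\frac25$ and $\sigma=\frac{25}{16}\tau^2$. By \eqref{E.tan}, $\tau<\frac25$, $\sigma<\frac14$ and $\sigma m\le\frac12\log m$. There are three cases.

Let $\ell=m-j$ with $j$ even. We need $\kappa e^{\sigma j}\ge\tau b_j$, and indeed
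\[
\kappa^2e^{2\sigma j}\ge\kappa^2(1+2\sigma j)=\frac4{25}+\frac{\tau^2j}2\ge\tau^2\,\frac{j+2}2\ge\tau^2b_j^2 .
\]

Let $\ell=m-j$ with $j$ odd. We need $\kappa\tau e^{\sigma j}\le b_j$. The inequality $e^{\sigma j}\le2\sqrt j$ holds at $j=1$ and at $j=m$. It therefore holds in between, since $\sigma j-\frac12\log j$ is convex. Hence
\[
\kappa\tau e^{\sigma j}\le\tfrac8{25}\sqrt j\le\sqrt{j/2}\le b_j .
\]

Finally, for $\ell>m$ we have $a_\ell\ge a(\frac34)\ge\frac34\sqrt{2/7}>\kappa\ge\kappa e^{\sigma(m-\ell)}$. \qed

\subsubsection{Proof of (ii)}

Let $t:=1/\tau=\tan(\pi(1-\mu)/2)$. By \eqref{E.tan}, $t^2\le\frac8{25}\delta^2$ and $\mu>\frac34$. Take $\kappa=\frac53t$ and $\sigma=\frac13t^2$.

Let $\ell=m-j$ with $j$ even. We need $\kappa e^{\sigma j}\ge t/b_j$. This holds because $b_j\ge\sqrt{3/8}>\frac35$.

Let $\ell=m-j$ with $j$ odd. We need $\kappa t\,b_je^{\sigma j}\le1$. Here $b_j\le\sqrt m$ and $e^{\sigma j}\le m^{8/75}\le m^{1/6}$. Therefore
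\[
\kappa t\,b_je^{\sigma j}\le\frac8{15}\,m^{-1/3}\log m\le\frac8{15}\cdot\frac3e<1 .
\]

Finally, for $\ell=m+j$ with $j\ge1$ we have $a_\ell^2\le j/2$. Thus
\[
a_\ell^2\,\kappa^2e^{-2\sigma j}\le\frac{\kappa^2}{4e\sigma}=\frac{25}{12e}<1,
\]
which gives $1/a_\ell>\kappa e^{-\sigma j}$. \qed

\subsubsection{Proof of (iii) and (iv)}

Let $m=3$ and $q:=a_4=a(1-\mu)$. The relation $a_\ell a_{\ell+1}=(\ell-\lambda)/2$ gives
\begin{equation}\label{E.low}
a_3=-\frac\mu{2q},\qquad a_2=\Big(1+\frac1\mu\Big)q,\qquad a_1=\frac{2+\mu}{1+\mu}\,a_3,\qquad
a_0=\Big(1+\frac3{2\mu}+\frac1{2(2+\mu)}\Big)q .
\end{equation}

If $\mu\le\frac25$, then $q\ge a(\frac35)>\frac38$ by \eqref{E.values}. From \eqref{E.low} and the monotonicity of $a$ we obtain the following table, which proves (iii).
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
\ell&0&1&2&3&\ge4\\\hline
\text{lower bound for }a_\ell&\frac{119}{64}&-\frac{16}{15}&\frac{21}{16}&-\frac8{15}&\frac38\\
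\frac95(-\frac23)^\ell&\frac95&-\frac65&\frac45&-\frac8{15}&\le\frac{16}{45}
\end{array}
\]

If $\mu\ge\frac23$, then $q\le a(\frac13)<\frac14$ by \eqref{E.values}. Now \eqref{E.low} gives
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccc}
\ell&0&1&2&3\\\hline
\text{lower bound for }1/a_\ell&\frac{64}{55}&-\frac12&\frac85&-\frac34\\
\frac98(-\frac78)^\ell&\frac98&-\frac{63}{64}&\frac{441}{512}&-\frac{3087}{4096}
\end{array}
\]
For $\ell=3+j$ with $j\ge1$, we have $\frac98(\frac78)^\ell\le e^{-j/8}$ and $a_\ell^2e^{-j/4}\le\frac j2e^{-j/4}\le2/e<1$. This proves (iv). \qed

\section{The crossing argument}\label{S.crossing}

We now construct homogeneous solutions of \eqref{E.thin}. The following criterion reduces the construction to an inequality for one test function in Gauss space.

\begin{theorem}\label{T.crossing}
Let $m\ge3$ be odd, let $\lambda_0\in(m,m+1)$, and let $\mathbf d=(d_0,\dots,d_r)$ be positive integers. Let $F:\R^{r+1}\to[0,\infty)$ be bounded and continuous at almost every point, with Hermite expansion $F=\sum_\beta F_\beta H_\beta$. Assume that
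\begin{equation}\label{E.negative}
\sum_\beta\frac{F_\beta^2}{a(\beta\cdot\mathbf d-\lambda_0)}<0 .
\end{equation}
Then $\F$ meets $(\lambda_0,m+1)$.
\end{theorem}

\subsection{Set up and functional setting}

Let $n\ge2$ and $\lambda\in(m,m+1)$. We give $\Sph^{n-1}$ its uniform probability measure, and write $\Pi_\ell$ for the projection onto spherical harmonics of degree $\ell$.

The Dirichlet eigenvalues of the hemisphere $\Sph^n_+$ are $j(j+n-1)$, with $j\ge1$ an integer. Hence each $v\in H^{1/2}(\Sph^{n-1})$ is the trace of a unique $g\in H^1(\Sph^n_+)$ with
\[
\Delta_{\Sph^n}g+\lambda(\lambda+n-1)g=0 .
\]
Let $A^\lambda v\in H^{-1/2}(\Sph^{n-1})$ be the outer normal derivative of $g$.

To compute $A^\lambda$, let $P(x)$ be a homogeneous harmonic polynomial of degree $\ell$. Separation of variables gives the $\lambda$-homogeneous harmonic function
\[
|X|^{\lambda-\ell}P(x)\;{}_2F_1\Big(p,p';p+p'+\tfrac12;\frac{|x|^2}{|X|^2}\Big),
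\qquad p=\frac{\ell-\lambda}2,\quad p'=\frac{\ell+\lambda+n-1}2,
\]
in $\{y>0\}$. By Gauss's connection formula \cite[Chapter 15]{NIST}, as $z\uparrow1$ the hypergeometric factor is a nonzero multiple of
\[
\frac1{\Gamma(p+\frac12)\Gamma(p'+\frac12)}-\frac{2\sqrt{1-z}}{\Gamma(p)\Gamma(p')}+O(1-z).
\]
Since $\sqrt{1-z}=y/|X|$, the operator $A^\lambda$ acts in degree $\ell$ as multiplication by
\begin{equation}\label{E.A}
A_\ell(\lambda)=2\,a(\ell-\lambda)\,a(\ell+\lambda+n-1).
\end{equation}

By Appendix \ref{A.gamma}, $|A_\ell(\lambda)|$ is comparable to $1+\ell$, and $\partial_\lambda\log|A_\ell(\lambda)|$ is bounded. Both statements are uniform in $\ell$ and locally uniform in $\lambda\in(m,m+1)$. Thus $A^\lambda:H^{1/2}\to H^{-1/2}$ is an isomorphism, and
\[
B_\lambda(w):=\langle w,(A^\lambda)^{-1}w\rangle=\sum_\ell\frac{\|\Pi_\ell w\|^2}{A_\ell(\lambda)}
\]
is a bounded quadratic form on $H^{-1/2}$ which depends continuously on $\lambda$ in norm.

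\begin{lemma}\label{L.crossing}
If $B_{\lambda_0}(w)<0$ for some nonnegative $w\in L^2(\Sph^{n-1})$, then $\F_n$ meets $(\lambda_0,m+1)$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of probability measures that belong to $H^{-1/2}(\Sph^{n-1})$. It is weakly closed. Put $E(\lambda):=\inf_{\mathcal K}B_\lambda$.

For $\ell\le m$, the quantities $\|\Pi_\ell w\|$ are weakly continuous and bounded on $\mathcal K$. For $\ell>m$, the eigenvalues $A_\ell(\lambda)$ are positive. Hence $B_\lambda$ is coercive and weakly lower semicontinuous on $\mathcal K$, and the infimum is attained. Since $E(\lambda)\le B_\lambda(1)$, the minimizers are bounded in $H^{-1/2}$, locally uniformly in $\lambda$. It follows that $E$ is continuous on $(m,m+1)$.

By hypothesis $E(\lambda_0)<0$. As $\lambda\uparrow m+1$, formulas \eqref{E.signs} and \eqref{E.A} show that $1/A_0\to+\infty$, while the finitely many negative coefficients $1/A_\ell$ tend to $0$. Since $\Pi_0w=1$ on $\mathcal K$, we get $E(\lambda)\to+\infty$. So $E(\lambda)=0$ for some $\lambda\in(\lambda_0,m+1)$.

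Let $w$ be a minimizer for this $\lambda$, and set $v:=(A^\lambda)^{-1}w\ne0$. Then $\langle w,v\rangle=0$. By scaling, $B_\lambda\ge0$ on all nonnegative elements of $H^{-1/2}$. Differentiating $B_\lambda(w+s\varphi)\ge0$ at $s=0^+$, for smooth $\varphi\ge0$, gives $v\ge0$.

Let $g$ be the extension of $v$ defined above, and let $u=|X|^\lambda g(X/|X|)$, reflected evenly in $y$. Then $u\in H^1_{\rm loc}$. Suppose that $\varphi\in H^1$ has compact support and that $u+\varphi\ge0$ on $\{y=0\}$. In polar coordinates,
\[
\int_{\{y>0\}}\nabla u\cdot\nabla\varphi
=|\Sph^{n-1}|\int_0^\infty s^{\lambda+n-2}\,\big\langle w,\varphi(s\,\cdot,0)\big\rangle\,ds\ge0,
\]
because $\langle w,\varphi(s\,\cdot,0)\rangle=\langle w,(u+\varphi)(s\,\cdot,0)\rangle\ge0$ for almost every $s$. The same holds in $\{y<0\}$. Hence $u$ is a nonzero $\lambda$-homogeneous solution.
\end{proof}

\subsection{Proof of Theorem \ref{T.crossing}}

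We realize the Gaussian variables of $F$ as limits of spherical harmonics of degrees $d_0,\dots,d_r$. Let $n=N(d_0+\dots+d_r)$, and label the coordinates of $\R^n$ as $x_{i,j,l}$, with $0\le i\le r$, $1\le j\le N$ and $1\le l\le d_i$. The polynomials
\[
Z_i(x):=N^{-1/2}\sum_{j=1}^N\ \prod_{l=1}^{d_i}x_{i,j,l}
\]
are harmonic and homogeneous of degree $d_i$, and they depend on disjoint sets of variables. We restrict $Z=(Z_0,\dots,Z_r)$ to the sphere $S$ of radius $\sqrt n$, which we identify with $\Sph^{n-1}$ by scaling. All limits below are taken as $N\to\infty$.

\begin{lemma}\label{L.limit}
The sequence $\big(\|\Pi_\ell F(Z)\|^2\big)_{\ell\ge0}$ converges in $\ell^1$ to $\big(\sum_{\beta\cdot\mathbf d=\ell}F_\beta^2\big)_{\ell\ge0}$.
\end{lemma}

\begin{proof}
Under $\gamma_n$, the central limit theorem shows that $Z$ converges to a standard Gaussian vector, with all its moments. The law of large numbers shows that $|\nabla Z_i|^2\to d_i$ in every $L^p$, $p<\infty$.

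The mean over $S$ of a homogeneous polynomial of degree $D$ is its Gaussian mean multiplied by $n^{D/2}/\int|x|^Dd\gamma_n$. For fixed $D$, this factor tends to $1$. So the joint moments of the $Z_i$ and the $|\nabla Z_i|^2$ have the same limits on $S$ as under $\gamma_n$. By the method of moments and uniform integrability, in $L^2(S)$,
\begin{equation}\label{E.moments}
\langle H_\beta(Z),H_{\beta'}(Z)\rangle\to\delta_{\beta\beta'},\qquad
\langle F(Z),H_\beta(Z)\rangle\to F_\beta,\qquad
\|F(Z)\|^2\to\sum_\beta F_\beta^2 .
\end{equation}

On $S$ we have
\[
\Delta_SZ_i=-\frac{d_i(d_i+n-2)}n\,Z_i,\qquad
\nabla_SZ_i\cdot\nabla_SZ_j=\delta_{ij}|\nabla Z_i|^2-\frac{d_id_j}n\,Z_iZ_j .
\]
The chain rule and the identity $\sum_id_i(\partial_i^2-z_i\partial_i)H_\beta=-(\beta\cdot\mathbf d)H_\beta$ then give
\[
\|(\Delta_S+\beta\cdot\mathbf d)H_\beta(Z)\|\to0 .
\]
The eigenvalues of $-\Delta_S$ are $\ell(\ell+n-2)/n$. For large $n$, those with $\ell\ne\beta\cdot\mathbf d$ are at distance at least $\frac12$ from $\beta\cdot\mathbf d$. Therefore
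\begin{equation}\label{E.pure}
\|H_\beta(Z)-\Pi_{\beta\cdot\mathbf d}H_\beta(Z)\|\to0 .
\end{equation}

By \eqref{E.moments} and \eqref{E.pure}, the lemma holds with $F$ replaced by a finite Hermite sum $F^M=\sum_{|\beta|\le M}F_\beta H_\beta$. Also, $\|F(Z)-F^M(Z)\|^2\to\sum_{|\beta|>M}F_\beta^2$ by \eqref{E.moments}. Letting $M\to\infty$ concludes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T.crossing} (completed)}]
By \eqref{E.A},
\[
\frac{\sqrt{2n}}{A_\ell(\lambda_0)}=\frac1{a(\ell-\lambda_0)}\cdot\frac{\sqrt{n/2}}{a(\ell+\lambda_0+n-1)} .
\]
The first factor is bounded in $\ell$. By \eqref{E.bounds}, the second lies in $(0,1]$ and tends to $1$ for each fixed $\ell$. Lemma \ref{L.limit} shows that $\sqrt{2n}\,B_{\lambda_0}(F(Z))$ converges to the sum in \eqref{E.negative}. So $B_{\lambda_0}(F(Z))<0$ for large $N$, and Lemma \ref{L.crossing} applies.
\end{proof}

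\subsection{The test function}

For $I\subset\{1,\dots,r\}$ and $\varepsilon\in\{\pm1\}^r$, write $\chi_I(\varepsilon)=\prod_{i\in I}\varepsilon_i$.

\begin{lemma}\label{L.test}
Let $k\ge4$ be a power of $2$ and $r=16k^2-1$. There is a bounded $F:\R^{r+1}\to[0,\infty)$, constant on each open orthant, with the following properties.
\begin{itemize}
\item[(a)] $F_0=1$ and $\sum_\beta F_\beta^2\le2^{r+1}$.
\item[(b)] If $\beta\ne0$ and $F_\beta\ne0$, then either $\beta_0$ is odd, or $\beta_0=0$ and $\beta_1+\dots+\beta_r\ge k+1$.
\item[(c)] The sum of $F_\beta^2$ over all $\beta$ with $\beta_0=1$ and $\beta_1+\dots+\beta_r=k$ is at least $2^k$.
\end{itemize}
\end{lemma}

\begin{proof}
We first recall the dual BCH code used in \cite{ABI}. Index the $r$ coordinates by the nonzero elements $\zeta$ of the field $\mathbb K$ with $r+1$ elements. Let $\mathcal D\subset\{\pm1\}^r$ be the image of the group homomorphism
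\[
\mathbb K^{k/2}\ni c\longmapsto\Big((-1)^{\Tr(c_1\zeta+c_2\zeta^3+\dots+c_{k/2}\zeta^{k-1})}\Big)_{\zeta\ne0},
\]
where $\Tr$ is the trace to $\mathbb F_2$. Then $|\mathcal D|\le(r+1)^{k/2}=(4k)^k$.

The mean of $\chi_I$ over $\mathcal D$ vanishes unless $\sum_{\zeta\in I}\zeta^j=0$ for all odd $j<k$. Squaring is additive in $\mathbb K$, so these equations imply the same ones for all $1\le j\le k$. By the Vandermonde determinant, this is impossible when $1\le|I|\le k$. Hence $W:=2^r|\mathcal D|^{-1}\mathbf 1_{\mathcal D}$ has Walsh coefficients
\begin{equation}\label{E.Walsh}
\widehat W(\emptyset)=1,\qquad\widehat W(I)=0\quad\text{for }1\le|I|\le k .
\end{equation}

If $f:\{\pm1\}^r\to\{\pm1\}$ is chosen uniformly at random, each $\widehat{Wf}(I)^2$ has expectation $1/|\mathcal D|$. We may therefore fix $f$ so that
\begin{equation}\label{E.mass}
\sum_{|I|=k}\widehat{Wf}(I)^2\ge\frac1{|\mathcal D|}\binom rk\ge\frac{(r/k)^k}{(4k)^k}\ge\Big(\frac{15}4\Big)^k .
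\end{equation}
For $(z_0,z)\in\R\times\R^r$, with signs taken coordinatewise, define
\[
F(z_0,z):=W(\sgn z)\big(1+f(\sgn z)\sgn z_0\big)\ge0 .
\]
Its Gaussian mean is $1$, and its mean square is $2^{r+1}/|\mathcal D|$. This is (a).

The function $\sgn$ has only odd Hermite coefficients, and the first one is $\sqrt{2/\pi}$. Thus the expansion of $\chi_I(\sgn z)$ involves only multi-indices which are odd on $I$ and zero off $I$. Together with \eqref{E.Walsh}, this gives (b). Finally, by \eqref{E.mass}, the sum in (c) is at least
\[
\Big(\frac2\pi\Big)^{k+1}\Big(\frac{15}4\Big)^k=\frac2\pi\Big(\frac{15}{2\pi}\Big)^k\ge2^k,
\]
where the last inequality holds for $k\ge4$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[\textbf{Proof of Theorem \ref{T.gap}}]
Let $\lambda>2$, $\lambda\notin\Z$, be the order of a profile. By Proposition \ref{P.obstruction}, $m=\lfloor\lambda\rfloor$ is odd, so $m\ge3$. The same proposition excludes all four ranges of $\mu$ in Proposition \ref{P.pairs}. Items (i) and (ii) give $\dist(\lambda,\Z)>\frac13\sqrt{\log m/m}$. This implies \eqref{E.gap}, because $\log t/t$ decreases for $t\ge3$. Items (iii) and (iv) give \eqref{E.first}.
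\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C.Liouville}}]
Assume $u\not\equiv0$, and let $H(R)$ be the mean of $u^2$ on $\partial B_R$. We use two standard facts \cite{ACS,FR}. Almgren's frequency $RH'(R)/(2H(R))$ is nondecreasing. If its limit $\lambda$ as $R\to\infty$ is finite, then a subsequence of $u(R\,\cdot)/\sqrt{H(R)}$ converges to a nonzero $\lambda$-homogeneous solution.

The growth assumption gives $\lambda\le\frac{17}5$, so $\lambda\le3$ by Theorem \ref{T.gap}. Therefore $H(R)\le H(1)R^6$ for $R\ge1$. Since $u^2$ is subharmonic, the pointwise bound follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T.examples}}]
Take $k$, $r$ and $F$ from Lemma \ref{L.test}, and set
\[
d:=2^{4(r+1)}+1,\qquad\mathbf d:=(d,2d,\dots,2d),\qquad m:=(2k+1)d,\qquad\tau:=2^{k/2-2}d^{1/4}.
\]
Then $m$ is odd and $\tau\ge2^{r+1}$. Define $\lambda_0=m+\mu$ by $\tan(\pi\mu/2)=\tau$, with $0<\mu<1$. We check \eqref{E.negative} by sorting its terms according to the degree $\ell=\beta\cdot\mathbf d$, which is always a multiple of $d$.

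By \eqref{E.bounds}, $a(t)\ge\frac12\sqrt d$ for all $t\ge d-1$. Hence, by \eqref{E.signs}, the term $\beta=0$ contributes $\tau/a(\lambda_0+1)\le2\tau/\sqrt d$. The terms with $\ell>m$ have $\ell-\lambda_0\ge d-1$. By (a), they contribute at most $2^{r+2}/\sqrt d\le2\tau/\sqrt d$.

By (b), every nonzero term with $0<\ell\le m$ has $\ell$ odd, and is therefore negative. The terms in (c) have $\ell=m$, where $a(m-\lambda_0)=-\tau b_0$ and $b_0\le1$. So they contribute at most $-2^k/\tau$. Altogether,
\[
\sum_\beta\frac{F_\beta^2}{a(\beta\cdot\mathbf d-\lambda_0)}\le\frac{4\tau}{\sqrt d}-\frac{2^k}\tau=\frac{2^{k-2}-2^k}\tau<0 .
\]

Theorem \ref{T.crossing} now gives $\lambda\in\F$ with
\[
0<m+1-\lambda<1-\mu=\frac2\pi\arctan\frac1\tau<\frac1\tau=4(2k+1)^{1/4}\,2^{-k/2}\,m^{-1/4}.
\]
As $k\to\infty$ along powers of $2$, we have $\sqrt{\log m}=(8\sqrt{\log2}+o(1))k$. Hence
\[
4(2k+1)^{1/4}2^{-k/2}=\exp\Big(-\Big(\frac{\sqrt{\log2}}{16}+o(1)\Big)\sqrt{\log m}\Big).
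\]
Since $\sqrt{\log2}/16>1/20$, the theorem follows.
\end{proof}

\appendix
\section{The basics about the Gamma quotient}\label{A.gamma}

Let $a(t)=\Gamma(\frac{t+1}2)/\Gamma(\frac t2)$. The functional equation and the reflection formula for $\Gamma$ give the meromorphic identities
\begin{equation}\label{E.recurrence}
a(t)\,a(t+1)=\frac t2,\qquad a(t)=\frac t{t+1}\,a(t+2),
\end{equation}
and
\begin{equation}\label{E.reflection}
a(-t)=-\tan\Big(\frac{\pi t}2\Big)\,a(t+1).
\end{equation}
The function $\psi=\Gamma'/\Gamma$ increases on $(0,\infty)$ and satisfies $\psi(s+1)-\psi(s)=1/s$. Hence $0<a'(t)/a(t)<1/t$ for $t>0$. In particular, $a$ is positive and increasing on $(0,\infty)$. Combining this with \eqref{E.recurrence}, we get
\begin{equation}\label{E.bounds}
\frac{t-1}2\le\frac{t^2}{2(t+1)}\le a(t)^2\le\frac t2\qquad(t>0).
\end{equation}
Finally, we used the two numerical bounds
\begin{equation}\label{E.values}
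a(\tfrac35)>\tfrac38,\qquad a(\tfrac13)<\tfrac14 .
\end{equation}
They follow from \eqref{E.recurrence} and \eqref{E.bounds} by rational arithmetic:
\begin{align*}
\Big(\frac83\,a(\tfrac35)\Big)^2&=\Big(\frac{13}{18}\cdot\frac{23}{28}\Big)^2a(\tfrac{33}5)^2\ge\Big(\frac{299}{504}\Big)^2\,\frac{1089}{380}>1,\\
\big(4\,a(\tfrac13)\big)^2&=\Big(\frac7{10}\cdot\frac{13}{16}\cdot\frac{19}{22}\cdot\frac{25}{28}\Big)^2a(\tfrac{31}3)^2\le\Big(\frac{1235}{2816}\Big)^2\,\frac{31}6<1 .
\end{align*}

\end{document}
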